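\documentclass{amsart}
\usepackage{amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{trace}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\abs}{abs}
\DeclareMathOperator{\diam}{diam}
\newcommand{\Hn}{\mathbf H^n}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\p}{\mathfrak p}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\op}{\mathrm{op}}

\begin{document}

\title{On the spectrum and size of orbifold quotients of hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

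\begin{abstract}
The known lower bounds for the size of a hyperbolic $n$-orbifold deteriorate quickly with $n$, although arithmetic orbifolds are known to be very large. The discrepancy is due to the non-arithmetic orbifolds, about which little is known in general.

This article proves a superrigidity theorem for real hyperbolic lattices under a spectral hypothesis. It implies that every non-arithmetic closed hyperbolic orbifold of dimension $n\geq150$ has an eigenvalue in $(0,10^6n)$ on tensors of degree six. The spectrum of hyperbolic space begins at or above $(n-1)^2/4$, so in high dimensions no non-arithmetic cocompact lattice is Ramanujan. We deduce a theorem of Kazhdan--Margulis type whose constants do not depend on the dimension: the bundle of orthonormal $6$-frames of every hyperbolic orbifold has diameter at least a universal constant. Torsion is allowed throughout.
\end{abstract}

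\maketitle
\tableofcontents

\section{Introduction}

A \emph{hyperbolic $n$-orbifold} is a quotient $\cO=\Gamma\backslash\Hn$, where $\Gamma$ is a lattice in the isometry group $G$ of real hyperbolic space. It is \emph{closed} if $\Gamma$ is cocompact, and \emph{arithmetic} if $\Gamma$ is an arithmetic lattice. With $K={\rm O}(n)$ we have $\cO=\Gamma\backslash G/K$, and $\Gamma\backslash G$ is the bundle of orthonormal frames of $\cO$.

Kazhdan and Margulis \cite{KM} proved that in each dimension these quotients cannot be arbitrarily small. H. C. Wang \cite{Wang} made this effective: $\Gamma\backslash G$ contains an embedded ball whose radius, in the natural normalization, does not depend on $n$. Adeboye, Wang and Wei \cite{AWW} turned such balls into explicit volume bounds for all irreducible symmetric spaces of non-compact type. But $K$ has dimension about $n^2/2$, and the uniformity of Wang's theorem is lost on dividing by it. The resulting bound for $\Vol(\cO)$ tends to zero faster than exponentially.

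The truth is expected to be the opposite. There is a $c_0>0$ such that, for all large $n$,
\begin{equation}\label{arithvol}
\Vol(\cO)\geq n^{c_0n^2}\quad\text{if $\cO$ is arithmetic}
\end{equation}
(see \cite{Belo,BeloEm,BeloICM}), and the smallest orbifolds are conjectured to be arithmetic. What is missing is a way to recognize arithmeticity from the geometry of $\cO$. The superrigidity theorems that do this for other symmetric spaces \cite{Margulis,Corlette92,GS} are false for $\Hn$.

We show that superrigidity holds for $\Hn$ in the presence of a modest spectral gap. Let $\lambda(\cO)$ be the least positive eigenvalue of the connection Laplacian $\nabla^*\nabla$ on tensor fields of degree $6$. Theorem~\ref{MainThm} states that, for closed orbifolds of dimension $n\geq150$,
\[
\cO\text{ non-arithmetic}\quad\Longrightarrow\quad\lambda(\cO)<10^6\,n .
\]
The point is that the bound is linear in $n$, while the spectrum of $\Hn$ lies above $(n-1)^2/4$. Thus every non-arithmetic orbifold of high dimension has an exceptional eigenvalue close to the bottom of the exceptional range. As far as we know, no spectral property of general non-arithmetic lattices was known before.

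This leads to a lower bound on size that is uniform in the dimension. Let $\cF=\Gamma\backslash G/{\rm O}(n-6)$ be the bundle of orthonormal $6$-frames of $\cO$. Theorem~\ref{FrameThm} gives a universal $\varepsilon>0$ such that
\[
\diam(\cF)\geq\varepsilon
\]
for every hyperbolic orbifold of every dimension $n\geq7$. In fact some ball of radius $\varepsilon$ contains only an exponentially small proportion of $\cF$. So this consequence of Wang's theorem survives division by nearly all of $K$. The space $\cF$ has dimension $7n-21$.

These results fall short of the conjecture. We have not been able to replace $6$-frames by points, or to prove that the minimal volume grows with $n$. Also, we know no orbifold of high dimension with $\lambda(\cO)\geq10^6n$, and there may be none. Theorem~\ref{MainThm} should be read as a property of all non-arithmetic orbifolds.

The proof uses equivariant harmonic maps, as in \cite{Corlette92,GS}. By Bochner's formula, the differential of such a map oscillates at a frequency of order at most $\sqrt n$. A larger spectral gap therefore forces every tensor built from it to be almost parallel. The target has dimension of order at most $n^2$, which leaves too little room for this unless the map is constant or totally geodesic. Section~\ref{Sec:Harm} treats the non-archimedean targets, Sections~\ref{Sec:Energy} and~\ref{Sec:Hess} the archimedean ones, and Section~\ref{Sec:Bounds} draws the consequences. Earlier work is reviewed in Section~\ref{history}.

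\section{Hyperbolic Orbifolds}\label{Sec:Orb}

This section fixes notation and records the form in which the spectral gap is used.

Let $N=n+1$ and $b=x_1^2+\dots+x_n^2-x_0^2$. Then $\Hn$ is the upper sheet of $b=-1$, and $G$ is the subgroup of ${\rm O}(b,\R)$ that preserves it. The \emph{canonical metric} on $G$ is the left-invariant metric given by $\frac12\tr(X^tY)$. It induces the metric of curvature $-1$ on $G/K$, and a metric on $\cF$.

Until the end of Section~\ref{Sec:Hess}, the lattice $\Gamma$ is cocompact, $\lambda=\lambda(\cO)$, and we assume
\begin{equation}\label{gap}
n\geq150,\qquad\lambda\geq10^6\,n .
\end{equation}
A tensor field on $\cO$ is a $\Gamma$-invariant tensor field on $\Hn$, and likewise for sections of other bundles. The symbol $\int$ denotes the \emph{mean value} over $\cO$. We write $|\cdot|$ for the Hilbert--Schmidt norm, $|\cdot|_{\op}$ for the operator norm, and $\|T\|^2=\int|T|^2$. Our Laplacian is $\Delta=-\nabla^*\nabla$.

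The holonomy group of $\Hn$ is ${\rm SO}(n)$, and $n>6$. Hence the parallel tensors of degree at most $6$ are the linear combinations of products of the metric. Let $\Pi$ be the orthogonal projection onto them. Multiplication by the metric embeds the tensors of degree $0$, $2$ and $4$ in those of degree $6$. So every tensor field $T$ of Sobolev class $H^1$ and even degree at most $6$ satisfies
\begin{equation}\label{poincare}
\|T-\Pi T\|^2\leq\lambda^{-1}\|\nabla T\|^2 .
\end{equation}

For a linear map $A$ between Euclidean or Hermitian spaces, put $\abs A=(A^*A)^{1/2}$. The inequality of Araki and Yamagami \cite{AY} states that
\begin{equation}\label{AY}
|\abs A-\abs B|\leq\sqrt2\,|A-B| .
\end{equation}

\begin{lemma}\label{rank}
Let $\cE$ be an irreducible parallel subbundle, of rank $d$, of the tensors of degree $1$, $2$ or $3$. Let $\mathcal W$ be a Euclidean vector bundle with a metric connection, let $\Phi$ be a Lipschitz section of $\Hom(\cE,\mathcal W)$, and let $S=\abs\Phi$.
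\begin{enumerate}
\item There is a constant $s\geq0$ with $\|\Phi\|^2=s^2d+\|S-s\|^2$ and $\|S-s\|^2\leq2\lambda^{-1}\|\nabla\Phi\|^2$.
\item If $\Phi$ has rank at most $2d/3$ at every point, then $\|\Phi\|^2\leq6\lambda^{-1}\|\nabla\Phi\|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The field $S$ is a tensor of degree $2$, $4$ or $6$. Applying \eqref{AY} in frames that are parallel along a curve gives $|\nabla S|\leq\sqrt2\,|\nabla\Phi|$. The tensor $\Pi S$ is a parallel symmetric endomorphism of $\cE$, so it is the scalar $s=d^{-1}\int\tr S$. Now (1) follows from \eqref{poincare}. In case (2) we have $(\tr S)^2\leq\frac23d\,|S|^2$. Hence $s^2d\leq\frac23\|\Phi\|^2$, and $\|S-s\|^2\geq\frac13\|\Phi\|^2$.
\end{proof}

\section{Harmonic Maps}\label{Sec:Harm}

Fix a torsion-free normal subgroup $\Gamma_0$ of finite index in $\Gamma$, contained in the identity component of $G$. Let $L$ be $\C$ or a finite extension of $\mathbb Q_p$. Call a homomorphism $\rho:\Gamma\to{\rm O}(b,L)$ \emph{admissible} if $\rho(\Gamma_0)$ is a Zariski dense subgroup of ${\rm SO}(b,L)$. Let $Y$ be the symmetric space or the Bruhat--Tits building of ${\rm SO}(b,L)$. The group ${\rm O}(b,L)$ acts properly on $Y$ by isometries.

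\begin{theorem}[Corlette \cite{Corlette88}; Gromov--Schoen {\cite[Theorems 6.4 and 7.1]{GS}}]\label{exist}
Let $\rho$ be admissible. There is a Lipschitz $\Gamma_0$-equivariant map $f:\Hn\to Y$ of least energy. If $L=\C$, any such map is smooth and harmonic.

If $L\neq\C$, any such map is locally a smooth harmonic map into an apartment, outside a closed set $\Sigma$ of Hausdorff dimension at most $n-2$. On each bounded domain there are Lipschitz functions $0\leq\psi_i\leq1$ that vanish near $\Sigma$ and tend to $1$ off $\Sigma$, such that the integral of $|\nabla df|\,|\nabla\psi_i|$ tends to zero.
\end{theorem}

The maps of least energy form a closed convex subset of the complete ${\rm CAT}(0)$ space of $\Gamma_0$-equivariant $L^2$ maps. The finite group $\Gamma/\Gamma_0$ acts on this subset by isometries, and so has a fixed point. We therefore take $f$ to be $\Gamma$-equivariant. If $f$ is constant, then $\rho(\Gamma)$ is bounded.

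\subsection{Non-archimedean targets}

\begin{prop}\label{padic}
If $L\neq\C$, every admissible $\rho$ has bounded image.
\end{prop}

\begin{proof}
Off $\Sigma$, Bochner's formula for a map into Euclidean space reads
\[
\tfrac12\Delta|df|^2=|\nabla df|^2-(n-1)|df|^2 .
\]
Multiply by $\eta^2\psi_i$, where $\eta$ is smooth with small support, and integrate by parts. Since $df$ is bounded, the term containing $\nabla\psi_i$ tends to zero. The Cauchy--Schwarz inequality, applied to the term containing $\nabla\eta$, shows that $\nabla df$ is square integrable. Summing over a partition of unity $\sum\eta^2=1$ gives $\|\nabla df\|^2=(n-1)\|df\|^2$.

The tensor $S=\abs(df)$ does not depend on the choice of apartment. It is bounded, and $|\nabla S|\leq\sqrt2\,|\nabla df|$ off $\Sigma$. As $\Sigma$ is closed and has zero $(n-1)$-dimensional measure, $S$ is of class $H^1$. So the proof of Lemma~\ref{rank} applies to $df$. An apartment has dimension at most $N/2\leq2n/3$. Hence $\|df\|^2\leq6n\lambda^{-1}\|df\|^2$, and $f$ is constant by \eqref{gap}.
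\end{proof}

\subsection{Archimedean targets}

Now let $L=\C$, so that $Y={\rm O}(N,\C)/{\rm O}(N)$. The map $f$ is a Hermitian metric on the flat bundle $\Hn\times\C^N$. Write the flat connection as $\nabla+\theta$, where $\nabla$ is unitary and $\theta$ is a $1$-form with Hermitian values. Up to a constant factor, $\theta$ is $df$. It takes values in a $\nabla$-parallel bundle $\p$ with fibre $i\,\so(N)$.

Indices will refer to an orthonormal frame of $\Hn$. Put
\[
H_{ij}=\nabla_i\theta_j,\qquad F_{ij}=[\theta_i,\theta_j],\qquad e=|\theta|^2,\qquad m=\int e .
\]
Flatness says that $H$ is symmetric and that $\nabla$ has curvature $-F$. Harmonicity says that $\sum_iH_{ii}=0$. Since $\Hn$ has curvature $-1$,
\begin{equation}\label{ricci}
\nabla_iH_{jk}-\nabla_jH_{ik}=-[F_{ij},\theta_k]+\delta_{jk}\theta_i-\delta_{ik}\theta_j .
\end{equation}
Contracting gives
\begin{equation}\label{div}
\Delta\theta_k=\sum_i\nabla_iH_{ik}=-(n-1)\theta_k+\sum_i[\theta_i,[\theta_i,\theta_k]] .
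\end{equation}
From this we get the formula of Eells and Sampson \cite{ES} and its integral:
\begin{equation}\label{bochner}
\tfrac12\Delta e=|H|^2+|F|^2-(n-1)e,\qquad\|H\|^2+\|F\|^2=(n-1)m .
\end{equation}

Our aim is to prove that $H=0$. For the representation $\Gamma\subset G$ itself one has $e=2n$. The first step is to show that no admissible representation has much more energy than this.

\section{The Energy of a Harmonic Map}\label{Sec:Energy}

We begin with linear algebra. Let $\theta=(\theta_1,\dots,\theta_n)$ be any Hermitian $N\times N$ matrices, with $F$ and $e$ as above. Put
\[
Q=\sum_i\theta_i^2,\qquad W_i=\theta_iQ^{-1/2},\qquad\Phi_{ijk}=W_iW_j\theta_k ,
\]
where $Q^{-1/2}$ is taken to be zero on the kernel of $Q$. Each $\theta_i$ vanishes on this kernel and has range in the range of $Q$. Therefore $\sum_iW_i^*W_i$ is the projection onto the range of $Q$, and
\[
W_iQ^{1/2}=\theta_i,\qquad|\Phi|^2=\tr Q=e .
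\]
The tensor $\Phi$ is a finitely correlated state in the sense of \cite{FNW}. It is a cubic expression in $\theta$, normalized so as to have the same size as $\theta$.

\begin{lemma}\label{lip}
The map $\theta\mapsto\Phi$ is $6$-Lipschitz. It is equivariant under ${\rm O}(n)\times{\rm U}(N)$.
\end{lemma}

\begin{proof}
Equivariance is clear. Let $\theta'$ be a second tuple. The matrix $Q^{1/2}$ is the absolute value of the column $(\theta_i)$, and
\[
(W_i-W_i')\,Q'^{1/2}=W_i\,(Q'^{1/2}-Q^{1/2})+\theta_i-\theta_i' .
\]
By \eqref{AY}, this tuple has norm at most $(1+\sqrt2)|\theta-\theta'|$. Now write
\[
\Phi_{ijk}-\Phi'_{ijk}=W_iW_j(\theta_k-\theta_k')+W_i(W_j-W_j')\theta_k'+(W_i-W_i')W_j'\theta_k' .
\]
The first term has norm at most $|\theta-\theta'|$. We have $\sum_k\theta_k'\theta_k'^*=Q'$ and $\sum_{j,k}(W_j'\theta_k')(W_j'\theta_k')^*=Q'$. So each of the other two terms has norm at most that of $((W_i-W_i')Q'^{1/2})_i$. The total is at most $(3+2\sqrt2)|\theta-\theta'|$.
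\end{proof}

Let $\Phi^0$ be the part of $\Phi$ that is traceless in each pair of the indices $i,j,k$. Let $\mu$ be the maximum of $|\sum\xi_i\theta_i|$ over unit vectors $\xi\in\R^n$.

\begin{lemma}\label{algebra}
We have $e\leq|\Phi^0|^2+4|F|+4\mu\sqrt e$.
\end{lemma}

\begin{proof}
Let $q=|Q|_{\op}$, which we may assume is positive. We show that $q$ is large if $\Phi^0$ is small, and that $F$ is large if $q$ is large.

For a Hermitian matrix $X$, put $\Psi(X)=\sum_i\theta_iX\theta_i$. This is the product of the row $(\theta_i)$, of operator norm $\sqrt q$, with the column $(X\theta_i)$. Hence
\begin{equation}\label{psi}
|\Psi(X)|^2\leq q\,\tr(XQX).
\end{equation}
The three contractions of $\Phi$ are the tuples
\[
\Psi(Q^{-1/2})\,W_k^*,\qquad W_i\,\Psi(Q^{-1/2}),\qquad\Psi(Q^{-1/2}\theta_jQ^{-1/2}).
\]
By \eqref{psi}, the first two have squared norm at most $qN$. The third has squared norm at most $q\sum_j\tr(Q^{-1/2}\theta_j^2Q^{-1/2})\leq qN$.

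The three maps $\R^n\to(\R^n)^{\otimes3}$ adjoint to the contractions have a Gram matrix with $n$ on the diagonal and $1$ off it. Its least eigenvalue is $n-1$. Therefore
\begin{equation}\label{eq}
e=|\Phi|^2\leq|\Phi^0|^2+\frac{3qN}{n-1}\leq|\Phi^0|^2+4q .
\end{equation}

Next choose a unit vector $w$ with $Qw=qw$, and let $u_i=\theta_iw$. Then $\sum|u_i|^2=q$ and $\sum\theta_iu_i=qw$. It follows that
\[
\sum_{i,j}\langle F_{ij}u_j,u_i\rangle=q^2-\sum_{i,j}\langle\theta_iu_j,\theta_ju_i\rangle .
\]
The left side is at most $|F|q$ in absolute value. The last sum is at most
\[
\sum_{i,j}|\theta_iu_j|^2=\tr\Big(Q\sum_ju_ju_j^*\Big)\leq e\,\Big|\sum_ju_ju_j^*\Big|_{\op}\leq e\mu^2 .
\]
For the final step, note that $\mu^2$ is the largest eigenvalue of the real symmetric matrix $(\tr\theta_i\theta_j)$. So $|\sum z_ju_j|\leq|\sum z_j\theta_j|\leq\mu$ for every unit vector $z\in\C^n$.

We have shown that $q^2\leq|F|q+e\mu^2$. Hence $q\leq|F|+\mu\sqrt e$, and the lemma follows from \eqref{eq}.
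\end{proof}

We return to the harmonic map.

\begin{prop}\label{energy}
The mean energy satisfies $m\leq37n$.
\end{prop}

\begin{proof}
By Lemma~\ref{lip}, $\Phi^0$ is a Lipschitz section with $|\nabla\Phi^0|\leq6|H|$. View it as a map from the traceless $3$-tensors to the complex $N\times N$ matrices, so that its real rank is at most $2N^2$. The traceless $3$-tensors are an orthogonal sum of four irreducible bundles. Each has rank at least $\binom n3\geq3N^2$. Apply Lemma~\ref{rank}(2) to each summand and use \eqref{bochner}. This gives
\[
\|\Phi^0\|^2\leq216\,\lambda^{-1}\|H\|^2\leq216\cdot10^{-6}\,m .
\]

Now apply Lemma~\ref{rank}(1) to $\theta$, viewed as a map from the tangent bundle to $\p$. Here $\mu=|S|_{\op}\leq s+|S-s|$. Thus
\[
\|\mu\|\leq\sqrt{m/n}+\sqrt{2nm/\lambda}\leq0.084\sqrt m .
\]
Finally, $\int|F|\leq\sqrt{nm}$ by \eqref{bochner}. Integrating the inequality of Lemma~\ref{algebra}, we obtain $m\leq4\sqrt{nm}+0.34\,m$. The proposition follows.
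\end{proof}

\section{The Hessian of a Harmonic Map}\label{Sec:Hess}

In this section we show that $H$, like $\theta$, has frequency of order at most $\sqrt n$, and conclude that it vanishes. The first estimate is of the type introduced by Simons \cite{Simons}.

\begin{lemma}\label{simons}
We have $\|\nabla H\|^2\leq2n\|H\|^2+24\int e|H|^2$.
\end{lemma}

\begin{proof}
Let $A_{ijk}$ be the right side of \eqref{ricci}, and let $B_k$ be the right side of \eqref{div}. Then
\[
\Delta H_{jk}=\sum_i[\nabla_i,\nabla_j]H_{ik}+\nabla_jB_k+\sum_i\nabla_iA_{ijk} .
\]
The three terms equal, respectively,
\begin{align*}
&-nH_{jk}-\sum_i[F_{ij},H_{ik}],\\
&-(n-1)H_{jk}+\sum_i\Big([H_{ij},[\theta_i,\theta_k]]+[\theta_i,[H_{ij},\theta_k]]+[\theta_i,[\theta_i,H_{jk}]]\Big),\\
&-H_{jk}-\sum_i\Big([[\theta_i,H_{ij}],\theta_k]+[F_{ij},H_{ik}]\Big).
\end{align*}
So $\Delta H+2nH$ is a sum of six double commutators. Its inner product with $H$ is a sum of $24$ complete contractions of $\theta\otimes\theta\otimes H\otimes H$. In none of them is a factor contracted with itself. By the Cauchy--Schwarz inequality, each is at most $e|H|^2$ in absolute value. Now integrate by parts.
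\end{proof}

Proposition~\ref{energy} controls only the mean of $e$, and $H$ might be concentrated where $e$ is large. The next lemma excludes this.

\begin{lemma}\label{weight}
We have $\int e|H|^2\leq4m\|H\|^2$.
\end{lemma}

\begin{proof}
Let $\psi=\max(e-2m,0)$. Multiply the first formula in \eqref{bochner} by $\psi$ and integrate. Since $\int\psi\Delta e\leq0$ and $\psi e\leq(e-m)^2$, we get
\[
\int\psi|H|^2\leq n\int\psi e\leq n\|e-m\|^2 .
\]
By \eqref{poincare} and $|\nabla e|\leq2\sqrt e\,|H|$, the right side is at most $4n\lambda^{-1}\int e|H|^2$. As $e\leq2m+\psi$, it follows that
\[
\int e|H|^2\leq2m\|H\|^2+\tfrac12\int e|H|^2 .\qedhere
\]
\end{proof}

The two lemmas and Proposition~\ref{energy} give
\begin{equation}\label{lowfreq}
\|\nabla H\|^2\leq(2+96\cdot37)\,n\,\|H\|^2\leq3600\,n\,\|H\|^2 .
\end{equation}

\begin{prop}\label{hessian}
The Hessian $H$ vanishes.
\end{prop}

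\begin{proof}
Let $\cS$ be the bundle of traceless symmetric $2$-tensors. Its rank is $d=\frac12n(n+1)-1$, and $\p$ has rank $d+1$. The idea is that a non-zero $H$ would almost identify $\cS$ with the Lie algebra $\so(N)$, whereas $\cS$ has no invariant bracket.

Suppose that $H\neq0$. View $H$ as a map $\cS\to\p$, and let $S=\abs H$. By Lemma~\ref{rank}(1) and \eqref{lowfreq}, there is an $s>0$ with
\begin{equation}\label{near}
\|S-s\|\leq0.085\,\|H\|,\qquad s\sqrt{d-2}\geq0.99\,\|H\| .
\end{equation}
At each point write $H=U_0S$, where $U_0:\cS\to\p$ is an isometric embedding. Put $U=U_0\min(S,s)$. This is the nearest point to $H$ in the convex set of maps of operator norm at most $s$. So $U$ is a well-defined Lipschitz section, and
\[
|\nabla U|\leq|\nabla H|,\qquad|U|_{\op}\leq s,\qquad|U-sU_0|\leq|S-s| .
\]

The formula $\Omega(X_1,X_2,X_3)=i\tr([X_1,X_2]X_3)$ defines a real, parallel, alternating $3$-form on $\p$. Since $\so(N)$ is simple, there is a $\kappa>0$ with $|\Omega(X,\cdot,\cdot)|^2=\kappa|X|^2$ for all $X\in\p$. Hence, for any linear maps $A_1,A_2,A_3:\cS\to\p$,
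\begin{equation}\label{trilinear}
|\Omega(A_1\cdot,A_2\cdot,A_3\cdot)|\leq\sqrt\kappa\,|A_1|\,|A_2|_{\op}|A_3|_{\op},
\end{equation}
and the same holds with the maps permuted.

Let $\omega=U^*\Omega$. It is a section of $\Lambda^3\cS^*$, and so a tensor of degree $6$. Up to a scalar, the only invariant trilinear form on traceless symmetric matrices is the trace of the product, which is symmetric. Therefore $\Pi\omega=0$. By \eqref{poincare}, \eqref{trilinear} and \eqref{lowfreq},
\[
\|\omega\|\leq\lambda^{-1/2}\cdot3s^2\sqrt\kappa\,\|\nabla H\|\leq0.18\,s^2\sqrt\kappa\,\|H\| .
\]

On the other hand, $|\Omega|^2=\kappa(d+1)$, and the image of $U_0$ is a hyperplane. So $|U_0^*\Omega|^2\geq\kappa(d-2)$. By \eqref{trilinear}, we have $|\omega-s^3U_0^*\Omega|\leq3s^2\sqrt\kappa\,|S-s|$. With \eqref{near} this gives
\[
\|\omega\|\geq s^2\sqrt\kappa\,\big(s\sqrt{d-2}-3\|S-s\|\big)\geq0.73\,s^2\sqrt\kappa\,\|H\| .
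\]
The two estimates are contradictory.
\end{proof}

We summarize the last three sections as a superrigidity theorem.

\begin{theorem}\label{super}
Let $\cO=\Gamma\backslash\Hn$ be closed, with $n\geq150$ and $\lambda(\cO)\geq10^6n$. Let $\rho:\Gamma\to{\rm O}(b,L)$ be admissible with unbounded image. Then $L=\C$, and there is an isomorphism $\so(n,1)\otimes\C\to\so(b,\C)$ that carries $\Ad\gamma$ to $\Ad\rho(\gamma)$ for every $\gamma\in\Gamma$.
\end{theorem}

\begin{proof}
By Proposition~\ref{padic}, $L=\C$. By Proposition~\ref{hessian}, the non-constant map $f$ has parallel differential. So it is a totally geodesic embedding, and is isometric up to scale. The transvections of $Y$ along $f(\Hn)$ generate a real subalgebra $\mathfrak h\cong\so(n,1)$ of $\so(b,\C)$. The element $\rho(\gamma)$ preserves $f(\Hn)$ and acts on it as $\gamma$. Hence $\Ad\rho(\gamma)$ acts on $\mathfrak h$ as $\Ad\gamma$. The map $\mathfrak h\otimes\C\to\so(b,\C)$ is a non-zero homomorphism between simple Lie algebras of equal dimension, so it is an isomorphism.
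\end{proof}

\section{Orbifold Bounds}\label{Sec:Bounds}

We now drop the standing assumption \eqref{gap} and prove the results announced in the introduction.

\begin{theorem}\label{MainThm}
Let $\cO$ be a closed hyperbolic orbifold of dimension $n\geq150$. If $\cO$ is not arithmetic, then $\lambda(\cO)<10^6n$.
\end{theorem}

\begin{proof}
Assume that $\lambda(\cO)\geq10^6n$. Let $E$ be the finitely generated field spanned over $\mathbb Q$ by the matrix entries of $\Gamma$. Let $k\subset E$ be generated by the numbers $\tr\Ad\gamma$, for $\gamma\in\Gamma_0$. An embedding $\sigma:E\to L$ gives a homomorphism $\rho_\sigma:\Gamma\to{\rm O}(b,L)$, which is admissible by Borel's density theorem.

We use the standard criterion for arithmeticity (see \cite{Vinberg} and \cite[\S12.2]{DM}). It says that $\Gamma$ is arithmetic if both of the following hold:
\begin{enumerate}
\item $\tr\Ad\gamma$ is an algebraic integer for every $\gamma\in\Gamma_0$;
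\item $\rho_\sigma(\Gamma_0)$ is bounded for every $\sigma:E\to\C$ that is not the identity on $k$.
\end{enumerate}

Suppose that $t=\tr\Ad\gamma$ is not an algebraic integer. Then $E$ has an embedding $\sigma$ into a $p$-adic field with $|\sigma(t)|>1$. The operator $\Ad\rho_\sigma(\gamma)$ has an eigenvalue of absolute value greater than one, so $\rho_\sigma$ is unbounded. This contradicts Theorem~\ref{super}, and proves (1). If $\sigma:E\to\C$ and $\rho_\sigma$ is unbounded, then Theorem~\ref{super} gives $\sigma(\tr\Ad\gamma)=\tr\Ad\gamma$ for all $\gamma$. This proves (2).
\end{proof}

\subsection*{Exceptional Spectrum and Volume}

A cocompact lattice is \emph{Ramanujan} if the representation of $G$ on the functions of mean zero in $L^2(\Gamma\backslash G)$ is tempered.

\begin{cor}\label{Raman}
If $n\geq4\cdot10^6+2$, no non-arithmetic cocompact lattice in $G$ is Ramanujan. For all large $n$, a closed hyperbolic $n$-orbifold with $\Vol(\cO)<n^{c_0n^2}$ has $\lambda(\cO)<10^6n$.
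\end{cor}

\begin{proof}
By Kato's inequality, the spectrum of $\nabla^*\nabla$ on tensors over $\Hn$ lies in $[(n-1)^2/4,\infty)$. If $\Gamma$ is Ramanujan, this interval contains all positive eigenvalues on $\cO$. For the stated $n$ we have $(n-1)^2/4\geq10^6n$. The second assertion follows from \eqref{arithvol}.
\end{proof}

\subsection*{The Bundle of Six-Frames}

Regard a $6$-frame at $x\in\Hn$ as an isometric embedding $v:\R^6\to T_x\Hn$. Along a path $(x_t,v_t)$ of unit speed in the canonical metric, $|\dot x_t|\leq1$ and $|\nabla_tv_t|_{\op}\leq1$. Let $\tau_{xy}$ denote parallel transport along the geodesic from $x$ to $y$. Let $V(r)$ be the volume of a ball of radius $r$ in $\Hn$.

\begin{prop}\label{sparse}
There are universal constants $\varepsilon,c,n_0>0$ with the following property. If $\cO$ is closed, $n\geq n_0$ and $\lambda(\cO)<10^6n$, then $\cF$ contains a metric ball of radius $\varepsilon$ whose volume is at most $e^{-cn}\Vol(\cF)$.
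\end{prop}

\begin{proof}
Decompose an eigentensor into traceless components, and choose one that is non-zero. If it is a function, replace it by its differential, which raises the eigenvalue by $n-1$. We obtain a traceless tensor field $T\neq0$, of degree $1\leq j\leq6$, with $\Delta T=-\lambda'T$ and $0<\lambda'\leq(10^6+1)n$.

Scale $T$ so that the maximum of $|T(w_1,\dots,w_j)|$, over all points and all unit vectors, is $1$. Choose $x_0$ and unit vectors $w_1,\dots,w_j$ at $x_0$ with $T(w_1,\dots,w_j)=1$. There are a $6$-frame $v_0$ at $x_0$ and unit vectors $\alpha_a\in\R^6$ with $w_a=v_0\alpha_a$. Define a $\Gamma$-invariant function on $6$-frames by
\[
\phi(x,v)=T_x(v\alpha_1,\dots,v\alpha_j).
\]
Then $|\phi|\leq1$, $\phi(x_0,v_0)=1$, and
\begin{equation}\label{vertical}
|\phi(x,v)-\phi(x,v')|\leq6\,|v-v'|_{\op} .
\end{equation}

\emph{Step 1: $\phi$ is rarely large.} Since $T$ is traceless, $\phi$ has mean zero on each fibre. A function of mean zero on ${\rm SO}(n)$ that is $\ell$-Lipschitz for the Hilbert--Schmidt metric is at least $t$ with probability at most $\exp(-(n-2)t^2/24\ell^2)$ \cite[Theorem 5.17]{Meckes}. So there is a universal $c_1>0$ such that, at every point, the proportion of frames with $\phi\geq\frac12$ is at most $e^{-c_1n}$.

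\emph{Step 2: $\phi$ stays large under parallel transport.} Let
\[
\tilde w_a(y)=\tau_{x_0y}w_a,\qquad\tilde w=\tilde w_1\otimes\dots\otimes\tilde w_j,\qquad u(y)=\langle T,\tilde w\rangle=\phi(y,\tau_{x_0y}v_0).
\]
Along a geodesic, the field $\tilde w_a$ is tangent to a totally geodesic $\mathbf H^3$ that contains $x_0$, $w_a$ and the geodesic. So on the unit ball about $x_0$, its first two covariant derivatives along unit speed geodesics are bounded by a universal constant. By the product rule, $\Delta\tilde w$ is a sum of at most $36n$ decomposable tensors of bounded norm. Hence $|\langle T,\Delta\tilde w\rangle|\leq C_1n$ on this ball, with $C_1$ universal.

The field $\tilde w$ is parallel in the radial direction. Green's formula therefore shows that the flux of $\nabla u$ through the sphere of radius $r$ about $x_0$ is the integral of $-\lambda'u-\langle T,\Delta\tilde w\rangle$ over the ball. The volume of the ball is at most $r/n$ times the area of the sphere. So the mean $M(r)$ of $u$ on the sphere satisfies
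\[
M'(r)\geq-(10^6+1+C_1)\,r\qquad(0<r\leq1).
\]
Since $M(0)=1$, there is a universal $R\in(0,1)$ with $M(r)\geq\frac78$ for $r\leq R$. Since $u\leq1$, we have $u\geq\frac34$ on at least half of the ball $B(x_0,R)$.

\emph{Step 3: comparison.} Let $\varepsilon\leq\frac1{48}$. Call a frame $(x,v)$ \emph{close} if it is within distance $\varepsilon$ of some $(x',v')\in\Gamma\cdot(x_0,v_0)$. Moving $x$ at unit speed, with $y$ fixed, rotates the transport $\tau_{xy}$ at a rate at most $\tanh(\frac12d(x,y))\leq1$. Hence
\[
|\tau_{xy}v-\tau_{x'y}v'|_{\op}\leq2\varepsilon\quad\text{for all }y .
\]
By Step 2 and \eqref{vertical}, we then have $\phi(y,\tau_{xy}v)\geq\frac12$ for all $y$ in a subset of $B(x,R+\varepsilon)$ of volume at least $\frac12V(R)$.

Fix $x$, and let $\beta$ be the proportion of frames at $x$ that are close. Consider the pairs $(v,y)$ with $y\in B(x,R+\varepsilon)$ and $\phi(y,\tau_{xy}v)\geq\frac12$. Each $\tau_{xy}$ preserves the measure on frames, so Step 1 bounds the measure of this set of pairs from above. We obtain
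\[
\tfrac12\beta\,V(R)\leq e^{-c_1n}V(R+\varepsilon)\leq e^{-c_1n}\left(\frac{\sinh(R+\varepsilon)}{\sinh R}\right)^nV(R).
\]
Choose $\varepsilon$ so small that $\sinh(R+\varepsilon)\leq e^{c_1/2}\sinh R$. Then $\beta\leq2e^{-c_1n/2}$ at every point $x$. The close frames form the preimage of a ball of radius $\varepsilon$ in $\cF$, and the proposition follows.
\end{proof}

\begin{theorem}\label{FrameThm}
There are universal constants $\varepsilon,c>0$ with the following property. Let $\cO$ be any hyperbolic orbifold of dimension $n\geq7$, and let $\cF$ be its bundle of orthonormal $6$-frames with the canonical metric. Then $\cF$ contains a metric ball of radius $\varepsilon$ whose volume is at most $e^{-cn}\Vol(\cF)$. In particular, $\diam(\cF)\geq\varepsilon$.
\end{theorem}

\begin{proof}
If $\cO$ is not closed, then $\cF$ is unbounded and has finite volume. It therefore has balls of radius $\varepsilon$ and arbitrarily small volume.

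Let $\cO$ be closed. A ball of radius $\varepsilon$ in $\cF$ lies over a ball of radius $\varepsilon$ in $\cO$. So it contains a proportion at most $V(\varepsilon)/\Vol(\cO)$ of $\cF$. For large $n$ we have $V(1)\leq1$, and the arithmetic case follows from \eqref{arithvol}. The non-arithmetic case follows, for large $n$, from Theorem~\ref{MainThm} and Proposition~\ref{sparse}.

In the finitely many remaining dimensions, $\Vol(\cO)$ has a positive lower bound by \cite{KM} or \cite{AWW}. It suffices to decrease $\varepsilon$ and $c$.
\end{proof}

\begin{remark}
The constants $150$ and $10^6$ have not been optimized. The degree $6$ enters twice: through the $3$-tensor $\Phi^0$ in Proposition~\ref{energy}, and through the $3$-form $\omega$ in Proposition~\ref{hessian}. Proposition~\ref{padic} uses only tensors of degree $2$.
\end{remark}

\section{History}\label{history}

This section places the results among earlier work on the size, arithmeticity and spectrum of hyperbolic orbifolds, and identifies the sources of the methods.

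\subsection*{Lower Bounds}
Explicit volume bounds for hyperbolic orbifolds of all dimensions were derived from Wang's theorem by Adeboye and Wei \cite{AW}, and improved in \cite{AWW}. The smallest arithmetic orbifolds were studied, using Prasad's volume formula, by Belolipetsky \cite{Belo} and by Belolipetsky and Emery \cite{BeloEm}. The survey \cite{BeloICM} describes the gap between the two kinds of bound. It also contains an example of Kapovich showing that the Margulis constant tends to zero with $n$. So the Margulis lemma cannot by itself give a constant that is independent of the dimension.

\subsection*{Bounds Independent of the Dimension}
Gendulphe \cite{Gendulphe} proved that non-compact hyperbolic manifolds of finite volume contain an embedded ball of universal radius. The corresponding question for closed manifolds is discussed by Philippe \cite{Philippe}, and is not settled here. For quotients of round spheres, Gorodski, Lange, Lytchak and Mendes \cite{GLLM} found a universal lower bound on the diameter. Their proof rests on a theorem of Green \cite{Green}, which uses the classification of finite simple groups. In Theorem~\ref{FrameThm} that role is played by superrigidity and the volumes of arithmetic groups.

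\subsection*{Superrigidity and Arithmeticity}
The passage from superrigidity to arithmeticity is due to Margulis \cite{Margulis}. Corlette \cite{Corlette92} and Gromov and Schoen \cite{GS} proved superrigidity for quaternionic and octonionic hyperbolic lattices by harmonic maps, using a parallel form that $\Hn$ does not have. Non-arithmetic real hyperbolic lattices exist in every dimension, by Gromov and Piatetski-Shapiro \cite{GPS}. Such a lattice has finite index in its commensurator \cite{Margulis}. It also has only finitely many maximal totally geodesic suborbifolds of finite volume and dimension at least two, by Bader, Fisher, Miller and Stover \cite{BFMS}. Theorem~\ref{MainThm} adds a spectral restriction to these.

Spectral gaps have been combined with harmonic maps before, to prove fixed point theorems for groups acting on simplicial complexes \cite{MTWang,IN}. The principle that a group with no unexpected invariant tensors of low degree must be large is familiar from Larsen's conjecture on linear groups \cite{GT}. Sections~\ref{Sec:Energy} and~\ref{Sec:Hess} can be seen as an approximate form of it.

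\subsection*{Exceptional Eigenvalues}
Eigenvalues of order $n$ were previously known to arise from special geometry. If $\cO$ carries a non-zero harmonic $1$-form, then the covariant derivative of that form is an eigentensor with eigenvalue $2n$. Millson \cite{Millson} constructed such forms on congruence covers of the standard arithmetic manifolds. Burger, Li and Sarnak \cite{BLS} found exceptional spectrum in congruence covers by inducing from subgroups. Both constructions use totally geodesic submanifolds. Theorem~\ref{MainThm} needs no such submanifold and no passage to a cover.

\end{document}
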